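# Beating the tree algorithm: nearly tight bounds for deterministic conflict resolution

Claude

*Autonomous unpublished manuscript*

## Abstract

At most $k$ of $n$ stations wish to transmit on a shared channel. In each slot everyone hears silence, a collision, or the name of the only transmitter. Equivalently, this is adaptive group testing with ternary identifying tests. The tree algorithms of the late 1970s solve the problem deterministically in $O(k\log(n/k))$ slots, and Greenberg and Winograd proved the lower bound $\Omega(k\log n/\log k)$ in 1985.

We show that neither bound is tight. We give a deterministic algorithm using $O(k\log n/(\log k)^{1/3})$ slots. For $(\ln n)^3\le k\le n^{1/2-\varepsilon}$ we prove a lower bound within a factor $O((\log\log n)^2)$ of this. In particular, for $k=n^\alpha$ with fixed $0<\alpha<1/2$, the complexity is $k(\log n)^{2/3+o(1)}$. The previous bounds in this range were $\Omega(k)$ and $O(k\log n)$.

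## 1. Introduction

### The problem

An unknown set $X\subseteq[n]$ of *active* stations has size at most $k$. A *test* is a set $T\subseteq[n]$. Its answer is:

- *silence*, if $T\cap X=\emptyset$;
- the name $x$, if $T\cap X=\{x\}$, in which case $x$ is *found*;
- *collision*, if $|T\cap X|\ge2$.

Let $\mathrm{CR}(n,k)$ be the least worst-case number of tests with which a deterministic adaptive algorithm finds every active station.

This is the identifying ternary model of Goodrich and Hirschberg [9]. It describes a multiple access channel with collision detection on which everyone hears a successful packet. A test is the set of stations that would transmit in the next slot if active. Extra control information in packets would not help, since a sender knows only its name and the common history.

### Previous results

The tree algorithms of Capetanakis [3], Hayes [12], and Tsybakov and Mikhailov [15] use $O(k+k\log(n/k))$ tests. Komlós and Greenberg [13] obtained the same bound without collision detection, where it is optimal by work of Clementi, Monti and Silvestri [5].

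With collision detection, Greenberg and Winograd [11] proved the lower bound $\Omega(k\log n/\log k)$. This leaves a gap of order $\log k$; see the surveys [2, 4]. When $k$ is a power of $n$, their bound is the trivial $\Omega(k)$. Randomized algorithms need only $O(k)$ tests in expectation. Goodrich and Hirschberg [9] improved the constant in that bound and asked whether $O(k)$ tests suffice deterministically.

A 2013 preprint of Vaya [16] announces a lower bound of $\Omega(k\log n)$ for deterministic conflict resolution. The later survey [2] still reports the Greenberg–Winograd bound. Theorem 1 below shows that $\Omega(k\log n)$ cannot hold when a success reveals its sender.

### New results

**Theorem 1.** For $2\le k\le n/2$,
$$
\mathrm{CR}(n,k)=O\!\left(\frac{k\log(n/k)}{(\log\min\{k,n/k\})^{1/3}}\right).
$$

Thus the tree algorithm is asymptotically suboptimal whenever $k\to\infty$ and $n/k\to\infty$.

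**Theorem 2.** Fix $\varepsilon>0$. For $n$ sufficiently large and $(\ln n)^3\le k\le n^{1/2-\varepsilon}$,
$$
\mathrm{CR}(n,k)=\Omega_\varepsilon\!\left(\frac{k\log n}{(\log k)^{1/3}(\log\log n)^2}\right).
$$
This holds even if $|X|=k$ is promised and the algorithm only has to output $X$.

This gives a negative answer to the question of Goodrich and Hirschberg even when $n$ is polynomial in $k$. Together the theorems determine the exponent of $\log k$.

**Corollary.** Suppose $n\to\infty$, $k\le n^{1/2-\varepsilon}$ and $\log\log n=(\log k)^{o(1)}$. Then
$$
\mathrm{CR}(n,k)=\frac{k\log n}{(\log k)^{1/3+o(1)}}.
$$

Theorem 2 also applies to the weaker, anonymous feedback $0,1,2{+}$. Theorem 1 does use the names of successful stations. It also uses fixed hash functions whose existence we prove by the probabilistic method.

### Methods

The algorithm combines tree splitting with *peeling*, familiar from erasure codes [14] and invertible Bloom lookup tables [10]. When a station is found, old collisions containing it are retested. We arrange the stored collisions on geometrically decreasing scales, so that one peeling cascade can resolve many collisions at only a few scales.

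The lower bound uses a random adversary that maintains a fractional active set. Its updates are martingale steps, in the spirit of stochastic localization [6]. They use the maximal-link argument from work on spread families [1, 8]. A pigeonhole lemma, in the spirit of the counting arguments for sunflowers [7], converts fractional commitments into actual stations. The proofs below do not rely on any of these results.

## 2. The algorithm

Logarithms in this section have base 2.

**Proposition 3.** For integers $2\le K\le n$, there is a deterministic algorithm that finds every element of any $X\subseteq[n]$ using
$$O\big((K+|X|)\log n/(\log K)^{1/3}\big)$$
tests.

To deduce Theorem 1, take $K=\min\{k,\lfloor n/k\rfloor\}$. Divide the stations into $\lceil k/K\rceil$ groups of size at most $n'=\lceil nK/k\rceil$, and apply the proposition to each group, padded to size $n'$. We have $\log n'=O(\log(n/k))$. The quantities $K+|X\cap\text{group}|$ sum to $O(k)$, which gives the theorem.

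For the proof of the proposition, put
$$
\ell=\log n,\qquad D=\lceil(\log K)^{1/3}\rceil,\qquad R=\lceil\ell/D\rceil,
$$
$$
j_r=\lceil K^{1-r/R}\rceil,\qquad m_r=2^{D+2}j_r\qquad(1\le r\le R).
$$
Note that $D^3=\Theta(\log K)=O(\ell)$, $R=O(\ell/D)$ and $R\le2\ell$.

### 2.1 Hash functions

**Lemma 4.** There are functions $h_r:[n]\to[m_r]$ such that every $B\subseteq[n]$ satisfies
$$
\sum_{r=1}^R\min\{2m_r,\ |B|-|h_r(B)|\}=O(|B|\ell/D^2).
$$

*Proof.* Choose all values independently and uniformly. Fix $B$ of size $b\ge1$. The numbers $m_r$ are within a factor 2 of a geometric progression with ratio $K^{-1/R}$. We split the indices into three ranges.

The indices with $m_r\le b$ contribute $O(b(1+R/\log K))=O(b\ell/D^2)$, by summing the progression.

There are $O(1+D^2R/\log K)=O(\ell/D^2)$ indices with $b<m_r<b2^{D^2}$. Each contributes at most $b$.

Let $Z$ be the sum of $b-|h_r(B)|$ over the remaining indices. Expose their values on $B$ one at a time. Each repeats an earlier value of the same function with conditional probability at most $2^{-D^2}$, and $Z$ counts these repetitions. Hence
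$$\mathbb E\,2^{D^2Z}\le2^{bR}\le n^{2b},\qquad\text{so}\qquad \Pr[Z\ge5b\ell/D^2]\le n^{-3b}.$$
A union bound over $B$ finishes the proof, since $\sum_{b\ge1}n^{-2b}<1$. ∎

### 2.2 The procedure

Stations already found are omitted from every test. The algorithm stores certain sets, called *cells*. It runs $\mathrm{Visit}([n],1)$, where $\mathrm{Visit}(U,r)$ does the following.

1. **Partition.** Split $U$ according to the value of $h_r$. Cut the classes into pieces of size at most $\lceil|U|/m_r\rceil$, using at most $2m_r$ pieces in total.
2. **Search.** Put the pieces at the leaves of a balanced binary tree, and identify each vertex with the union of the pieces below it. Test the root. Whenever an internal vertex gives a collision, test its children. Store each leaf that gives a collision as a cell.
3. **Peel.** For each station found in step 2 or during this step, retest every stored cell containing it. Continue until no retest is pending.
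4. **Recurse.** If step 2 created no cells, return. If it created fewer than $2j_r$, put them in one batch. Otherwise divide them into batches of between $j_r$ and $2j_r$ cells. For each batch in turn, call $\mathrm{Visit}(U',r+1)$, where $U'$ is its union.

We call $r$ the *level* of the call. If a cell is created, then $|U|>m_r$ and each piece has size at most $2|U|/m_r$. Thus $|U'|\le2^{-D}|U|$. A call at level $R+1$ would have $2\le|U|\le n2^{-DR}\le1$, so there is no such call.

Step 2 either finds each unfound active station of $U$ or places it in a cell. By induction, when $\mathrm{Visit}(U,r)$ returns, all of $X\cap U$ has been found.

### 2.3 Counting tests

**Lemma 5.** The algorithm creates $O(|X|\ell/D^2)$ cells.

*Proof.* After step 3, no cell contains exactly one unfound active station. Indeed, this holds just after the cell's most recent test, and any later discovery inside it would have caused another test.

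Call the set $B$ of stations found during steps 2 and 3 of one call a *block*. The blocks partition $X$. Charge each cell to the block in which its last active station is found. The cell contains at least two elements of that block. For a cell created in the same call, this follows from its collision. For an older cell, it follows from the preceding paragraph.

Every cell charged to $B$ was created by a call on the recursion stack at the time $B$ was found, because completed calls contain no unfound active stations. The stack has at most one call at each level. The cells of its level-$r$ call are disjoint, there are at most $2m_r$ of them, and $h_r$ is constant on each. So at most
$$\min\{2m_r,\ |B|-|h_r(B)|\}$$
of them contain two elements of $B$. Apply Lemma 4 and sum over the blocks. ∎

*Proof of Proposition 3.* Calls at the same level have disjoint sets. Each station therefore lies in at most $R$ cells, and peeling costs at most $R|X|$ tests.

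Consider a search at level $r$ in which $a$ pieces initially contain an unfound active station. At depth $i$, at most $\min\{2^i,a\}$ vertices give a collision. The search therefore costs
$$O\big(1+a+a\log(2m_r/a)\big)=O(aD+j_r),$$
where we used $a\log(j_r/a)\le j_r$. Each of the $a$ pieces becomes a cell or yields a station. By Lemma 5, the terms $aD$ sum to $O(|X|\ell/D)$ over all calls.

It remains to sum the terms $j_r$. If level $r$ has only one call, it contributes at most $K$. Otherwise, for each level-$r$ call, take its nearest ancestor, possibly itself, that has a sibling. This ancestor was formed from at least $j_r$ cells, so its set contains at least $2j_r$ elements of $X$. It has exactly one descendant at level $r$. The chosen ancestors therefore have disjoint sets, and level $r$ contributes at most $|X|$.

The total is $O(R(K+|X|)+|X|\ell/D)=O((K+|X|)\ell/D)$. ∎

## 3. A double-cover lemma

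An adversary must eventually put two active stations in every test that it answered with a collision. The next lemma finds sets that do this efficiently.

**Lemma 6.** Let $d,\Delta\ge1$ and $t\ge2$ be integers, and let $\omega>0$. Put
$$\delta=\lceil\Delta/d\rceil,\qquad\Gamma=8d\Delta t^{1/d}.$$
Let $G$ be a set of at most $t$ points with nonnegative weights. Let $(A_x)_{x\in J}$ be subsets of $G$, each of size at most $\Delta$ and weight at least $\omega$. Suppose that
$$|J|>n_0:=16dt(e\Gamma)^{2\delta}.$$
Then there is a nonempty $Z\subseteq J$ such that the points lying in $A_x$ for at least two indices $x\in Z$ have total weight at least $\omega|Z|/(16d)$.

*Proof.* We first pass to a single scale. Let $\sigma=t^{1/d}$. The *density* of a point is the fraction of indices $x\in J$ for which it lies in $A_x$. For $0\le i<d-1$, let $G_i$ consist of the points with density in $(\sigma^{-i-1},\sigma^{-i}]$. Let $G_{d-1}$ contain the remaining points. The densities sum to at most $\Delta$, and $|G|\le\sigma^d$. Hence, for every $i$, we have $|G_i|\le\Delta\sigma^{i+1}$, and the densities in $G_i$ are at most $\sigma^{-i}$.

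Each $A_x$ can be cut into at most $2d$ parts, each of size at most $\delta$ and contained in one $G_i$. Choose a part $P_x$ of weight at least $\omega'=\omega/(2d)$. For some $i$, the set $J'=\{x:P_x\subseteq G_i\}$ has size at least $|J|/d$. Put $b=\lceil\sigma^i/(8d)\rceil$. Then $b\le t$ and $|G_i|\le\Gamma b$.

Let $U$ be a uniformly random $b$-subset of $J'$. For $x\in U$, call a point of $P_x$ *shared* if it lies in $P_y$ for another $y\in U$. Conditional on $x\in U$, each point of $P_x$ is shared with probability at most $(b-1)d\sigma^{-i}\le1/8$. Let $s_x$ be the fraction of the weight of $P_x$ that is shared. Call $U$ *good* if $\sum_{x\in U}s_x\le b/4$. By Markov's inequality, at least half of the $b$-subsets are good.

The union $\bigcup_{x\in U}P_x$ is a subset of $G_i$ of size at most $b\delta$. The number of such subsets is at most
$$\Gamma^{b\delta}(1+1/\Gamma)^{|G_i|}\le(e\Gamma)^{b\delta}.$$
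So some family of good sets with a common union contains at least a fraction $\frac12(e\Gamma)^{-b\delta}$ of all $b$-subsets. Fix $U$ in this family. The fraction of $b$-subsets meeting $U$ in at least $b/2$ elements is at most
$$2^b(b/|J'|)^{b/2}<\tfrac12(e\Gamma)^{-b\delta}.$$
The family therefore contains a set $U'$ with $|U\cap U'|<b/2$.

Take $Z=U\cup U'$. For $x\in U\setminus U'$, every point of $P_x$ also lies in $P_y$ for some $y\in U'$, so it is covered twice. The unshared points of these sets $P_x$ are distinct. Their total weight is at least
$$\omega'\sum_{x\in U\setminus U'}(1-s_x)\ge\frac{b\omega'}4\ge\frac{\omega|Z|}{16d}.\qquad∎$$

## 4. The lower bound

We construct a random adversary against a fixed deterministic algorithm. It records each unexplained collision as a *claim*, backed by about one unit of fractional mass. Claims may share mass. When mass becomes too concentrated on a station, it is discarded. If discarding endangers many claims, Lemma 6 satisfies them with few actual stations.

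### 4.1 Parameters and state

In this section put
$$
\ell=\ln n,\qquad L=\ln\ell,\qquad d=\lceil(\ln k)^{1/3}\rceil,\qquad\Delta=\left\lceil\frac{\ell}{dL^2}\right\rceil,
$$
$$
t=\left\lfloor\frac{ck\ell}{dL^2}\right\rfloor,\qquad M=\frac{c_1tL}{\ell},\qquad\tau=n^{-1/2},\qquad\theta=\ell^{-15\Delta-1},\qquad q=\frac{\theta}{1+\theta}.
$$
We choose $c_1$ large in terms of $\varepsilon$, then $c$ small, and finally $n$ large. Implied constants do not depend on $c$. We will show that $t$ tests do not suffice.

We have $2\le\Delta\le\ell$, $\ell^\Delta=n^{o(1)}$, $k\le t\le k\ell$ and $2\le M\le k$.

Let $\delta,\Gamma,n_0$ be as in Lemma 6. Since $\ln t\le2d^3$,
$$
\delta\ln(e\Gamma)=O\!\left(\Big(\frac{\ell}{d^2L^2}+1\Big)(L+d^2)\right)=o(\ell).
$$
Consequently
$$n_0\le n^{1/2-\varepsilon+o(1)}.\tag{1}$$

The adversary maintains three things.

- Disjoint sets $Y$ and $N$ of stations declared active and inactive. These sets only grow.
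- A collection $\mathcal C$ of claims. Each claim $C$ has a set of stations $\operatorname{set}(C)$, a *target* $u_C\in(0,1]$, and a *survival value* $\pi_C\in(0,1]$.
- A nonnegative measure $w$ on *atoms* $(x,A)$, where $x\in[n]$ and $A\subseteq\mathcal C$. The claims in $A$ are the atom's *labels*. If the atom has positive mass, then $x\notin N$ and $x\in\operatorname{set}(C)$ for all $C\in A$.

Write $W(x)=\sum_Aw(x,A)$ and $W(E)=\sum_{x\in E}W(x)$. For any measure $\mu$ on atoms, possibly signed, let $\mu[A]$ be the total mass of the atoms whose labels include all of $A$. We abbreviate $\mu[\{C\}]$ to $\mu[C]$.

Initially $Y$, $N$ and $\mathcal C$ are empty, and $w(x,\emptyset)=M/n$ for every $x$.

The *weight* of a claim is $\varphi_C=\ell^{2(1-u_C)}$. A claim is *healthy* if
$$u_C>\tfrac12,\qquad|w[C]-u_C|<\tfrac14,\qquad\pi_C>1/\ell.\tag{2}$$
A healthy claim has $\varphi_C<\ell$ and $1/4<w[C]<2$.

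### 4.2 The adversary

To **remove** a claim, delete it from $\mathcal C$ and erase its label from all atoms, merging atoms that become identical. This changes neither $W$ nor $w[A]$ for any set $A$ of other claims.

To **buy** a claim $C$, put two stations of $\operatorname{set}(C)\setminus N$ into $Y$ and remove $C$. To **tidy**, buy every unhealthy claim.

**Flip($T$).** This operation is used when $W(T)\ge1/\ell$. For $S\subseteq\mathcal C$, let
$$I_S=\{(x,A):x\in T,\ A\supseteq S\}.$$
Choose $S$ maximizing $\ell^{15|S|}w(I_S)$. Put $m=w(I_S)$, and let $\nu$ be the restriction of $w$ to $I_S$, divided by $m$. Atoms of positive mass will always have at most $\Delta$ labels, so $|S|\le\Delta$. Maximality gives
$$m\ge\ell^{-15|S|-1}\ge\theta,\qquad\nu[A]\le\ell^{-15|A|}\quad\text{whenever }A\cap S=\emptyset.\tag{3}$$

Define
$$u=\min_{C\in S}u_C,\qquad f(x,A)=\max_{C\in A\cap S}\frac{u}{u_C},\qquad g=u\nu-fw.$$
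An empty minimum is 1 and an empty maximum is 0, so $0\le f\le1$.

Let $\xi=1$ with probability $q$ (*heads*), and $\xi=-\theta$ otherwise (*tails*). Then $\mathbb E\xi=0$ and $\mathbb E\xi^2=\theta$. Replace $w$ by $w+\xi g$, which is nonnegative by (3). Then update the claims.

- On tails, multiply $\pi_C$ by $1-q=1/(1+\theta)$ for every $C\in S$.
- On heads, the new measure is $(1-f)w+u\nu$. Create a claim $C^*$ with
$$\operatorname{set}(C^*)=T\cap\bigcap_{C\in S}\operatorname{set}(C),\qquad u_{C^*}=u,\qquad\pi_{C^*}=1.$$
Attach the label $C^*$ to the summand $u\nu$ only. Remove all claims in $S$.

Finally, tidy.

**Discard($E$).** Split the set of stations $E$ into at most $1+4LW(E)$ *chunks*, each of mass at most $1/(2L)$. Process each chunk as follows.

1. Call a station *overloaded* if it carries an atom $(x,A)$ of positive mass with $\sum_{C\in A}\varphi_C\ge\ell$. While more than $n_0$ stations are overloaded, apply Lemma 6 to them, with one such label set for each, $G=\mathcal C$ and $\omega=\ell$. Add the resulting set $Z$ to $Y$, and remove the claims it covers twice.
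2. Let $\kappa$ be the restriction of $w$ to the stations of the chunk. Replace $w$ by $w-\kappa$ and each $u_C$ by $u_C-\kappa[C]$. Tidy.

**Answering a test $T$.** One *round* consists of these steps.

1. Repeat Flip($T$) as long as $W(T)\ge1/\ell$ and no heads has occurred in this round.
2. While some atom $(x,A)$ of positive mass has $|A|\ge\Delta$, add $x$ to $Y$, remove every claim whose set contains two stations of $Y$, and run Discard($\{x\}$).
3. Run Discard($E$), where $E$ consists of all $x$ with $W(x)\ge\tau$, together with all of $T$ if no heads occurred.
4. If heads occurred, answer collision. Otherwise add $T\setminus Y$ to $N$ and give the answer determined by $T\cap Y$.

We may assume that the algorithm makes exactly $t$ tests. After the last round, run Discard($[n]$) without changing $N$.

### 4.3 Validity

The following facts hold by construction. At most $t$ claims are ever created. All claims are healthy before each flip and each chunk. A station of mass zero never regains mass. At the start of a round, $W(x)<\tau$ for all $x$, and atoms of positive mass have fewer than $\Delta$ labels. A round adds at most one label to an atom.

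**Lemma 7.** At all times $W(x)\le n^{-1/2+o(1)}$, and all the operations above can be carried out. At the end, every $X$ with $Y\subseteq X\subseteq[n]\setminus N$ is consistent with all the answers.

*Proof.* A claim is healthy before each flip, so $1\le2\ell\pi_C\le2\ell$ for as long as it exists. Consider
$$\sum_Aw(x,A)\prod_{C\in A}(2\ell\pi_C).$$
This is at least $W(x)$, and at the start of a round it is at most $\tau(2\ell)^\Delta$. Erasing labels does not increase it. Neither does tails: an atom gains mass only if it has a label in $S$, and then by a factor of at most $1+\theta$. The single possible heads multiplies $W(x)$ by at most $1+1/\theta$. Hence
$$W(x)\le\tau(2\ell)^\Delta(1+1/\theta)=n^{-1/2+o(1)}.$$
In particular, chunks can be formed greedily.

Every claim present during a round has mass above $1/4$, either at the start of the round or when it is created. So its set has at least two stations outside $N$. Since $N$ changes only at the end of the round, the claim can be bought when required. The same holds during the final discard.

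Each past test $T$ satisfies one of two conditions:

- $T\subseteq Y\cup N$, and its answer is the one determined by $T\cap Y$;
- its answer was collision, and it contains either two stations of $Y$ or the set of a current claim.

These conditions persist, because a claim is removed only when its set has two stations of $Y$ or when it is replaced by a claim on a subset. After the final discard there is no mass, so no healthy claim remains. Consistency follows. ∎

We must now show that $Y$ is small and that $[n]\setminus N$ is large.

The expected number of flips is at most $t/q$, and the potentials used below are bounded for fixed $n$. We may therefore sum their conditional expected increments. There are at most $t$ heads, and each claim belongs to the set $S$ of at most one heads. Since every flip gives heads with probability $q$,
$$\mathbb E\sum_{\text{flips}}q\le t,\qquad\mathbb E\sum_{\text{flips}}q|S|\le t.\tag{4}$$

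### 4.4 Claims stay close to their targets

**Lemma 8.** The expected number of claims bought while violating the second or third condition of (2) is $O(t/\ell)$.

*Proof.* For each claim, $\mathbf 1[C\text{ is present}]/\pi_C$ is a nonnegative supermartingale starting at 1. So $C$ reaches $\pi_C\le1/\ell$ while present with probability at most $1/\ell$. This handles the third condition.

For the second, define
$$\lambda_C=\ell^6\pi_C^4,\qquad\lambda_A=\prod_{C\in A}\lambda_C,\qquad
e_A=\begin{cases}w[C]-u_C&\text{if }A=\{C\},\\ w[A]&\text{if }|A|\ge2,\end{cases}$$
and let
$$Q=\sum_{\emptyset\ne A\subseteq\mathcal C}\lambda_Ae_A^2.$$
Initially $Q=0$. Removing a claim only deletes terms. Discarding mass leaves the singleton terms unchanged and does not increase the others. Buying a claim with $|e_C|\ge1/4$ lowers $Q$ by at least $\ell^2/256$. By (4), it suffices to show that a flip, before tidying, increases $Q$ by at most $q$ in expectation.

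Before the flip, $\ell^2\le\lambda_C\le\ell^6$. Let $Q_S$ be the sum of the terms with $A\cap S\ne\emptyset$. By (3) and the bound on the number of labels,
$$
\eta:=\sum_{\substack{A\ne\emptyset\\A\cap S=\emptyset}}\lambda_A\nu[A]^2
\le\sum_{A\ne\emptyset}\ell^{-9|A|}\nu[A]
\le(1+\ell^{-9})^\Delta-1\le2\ell^{-8}.
$$
There are three kinds of terms.

*Old terms disjoint from $S$.* Here $e_A$ becomes $e_A+\xi g[A]$, so the term increases by $\theta\lambda_Ag[A]^2$ in expectation. Since $0\le(fw)[A]\le\sum_{C\in S}w[A\cup\{C\}]$, Cauchy–Schwarz gives
$$g[A]^2\le\nu[A]^2+\Delta\sum_{C\in S}e_{A\cup\{C\}}^2.$$
Also $\lambda_A\le\ell^{-2}\lambda_{A\cup\{C\}}$, and the sets $A\cup\{C\}$ are distinct for distinct pairs $(A,C)$. These terms therefore increase by at most $\theta(\eta+Q_S/\ell)$ in expectation.

*Old terms meeting $S$.* On heads these terms disappear. We show that on tails their sum does not increase. Primes denote values after tails.

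For $|A|\ge2$ we have $0\le e'_A\le(1+\theta)e_A$. For $C\in S$, write
$$(fw)[C]=\frac{u}{u_C}w[C]+r_C,\qquad\text{where}\quad0\le r_C\le\sum_{C'\in S\setminus\{C\}}w[\{C,C'\}].$$
Since $\nu[C]=1$, we get $g[C]=-(u/u_C)e_C-r_C$. Thus $|e'_C|\le(1+\theta)|e_C|+\theta r_C$, and
$$(e'_C)^2\le(1+\theta)^3e_C^2+\theta(1+\theta)r_C^2.$$
Cauchy–Schwarz, applied as above, gives $\sum_{C\in S}\lambda_Cr_C^2\le2Q_S/\ell$. With the old coefficients, the terms meeting $S$ therefore sum to at most
$$\big((1+\theta)^3+2\theta(1+\theta)/\ell\big)Q_S\le(1+\theta)^4Q_S.$$
The update of the survival values divides each of their coefficients by at least $(1+\theta)^4$. So their new sum is at most $Q_S$ on tails, and their expected change is at most $-qQ_S$.

*New terms.* These appear only on heads. We have $e_{C^*}=0$, and $e_{A\cup\{C^*\}}=u\nu[A]$ for nonempty $A$ disjoint from $S$. They sum to at most $\ell^6\eta$.

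Since $\theta\le2q$, the total expected change is at most
$$\theta\eta+\theta Q_S/\ell-qQ_S+q\ell^6\eta\le q.\qquad∎$$

### 4.5 Many stations remain possible

Let $V(x)$ be $W(x)$ plus the mass discarded so far at $x$. Only flips change $V(x)$, and they do so only before $x$ is discarded. Each $V(x)$ is a martingale. In particular, the total mass discarded, including the final discard, has expectation $M$.

**Lemma 9.** If $c_1$ is large enough in terms of $\varepsilon$, then $|[n]\setminus N|>k$ at the end with probability at least $4/5$.

*Proof.* Put $p=M/n$ and
$$H=\sum_xV(x)\ln(V(x)/p).$$
Initially $H=0$. Before any labels are changed, a flip multiplies the mass of each atom by $1+\xi a$, where $a=u/m-f$ on $I_S$ and $a=-f$ elsewhere. By the martingale property and the log-sum inequality, the expected increase of $H$ is at most
$$\sum_{(x,A)}w(x,A)\,\mathbb E\big[(1+\xi a)\ln(1+\xi a)\big].$$

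If $a\le0$, then $|a|\le f$, and the inequality $z\ln z\le z(z-1)$ bounds the expectation by $\theta f^2$. Such atoms contribute at most $\theta\sum_{C\in S}w[C]\le2\theta|S|$.

If $a>0$, then the atom lies in $I_S$ and $a\le1/m$. Tails contributes a nonpositive amount, and $(1+a)\ln(1+a)\le a(1+\ln(1+a))$. Such atoms contribute at most $q(1+\ln(1+1/m))$.

By (3), the expected increase is $O(qL(1+|S|))$. By (4), at the end $\mathbb EH\le c_0tL$ for an absolute constant $c_0$.

Let $M'$ be the sum of the final values $V(x)$ that are at least $\tau$. Every term of $H$ is at least $-p/e$, and $\ln(\tau/p)\ge\varepsilon\ell$. Hence $H\ge\varepsilon\ell M'-M/e$. Take $c_1=100c_0/\varepsilon$. Then $\mathbb EM'\le M/50$, so $M'\le M/5$ with probability at least $9/10$.

Before the final discard, all discarded mass not counted in $M'$ comes from tests without heads or from step 2 of a round. Each such event accounts for at most $1/\ell$. There are at most $t$ events of the first kind.

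Each iteration of step 2 uses a new station and involves $\Delta$ claims. A claim is removed no later than the second iteration that involves it. Thus
$$\text{step 2 of the rounds has at most }2t/\Delta\text{ iterations in total.}\tag{5}$$
These other discards therefore total at most $2t/\ell=o(M)$.

Finally, the total mass of $g$ has absolute value at most $\max\{1,2|S|\}$. By (4) and $|S|\le\Delta$, the martingale $\sum_xV(x)$ has variance $O(t\Delta)$. This is $o(M^2)$, because $t\ge k\ge\ell^3$ and $L\to\infty$. By Chebyshev's inequality, $\sum_xV(x)\ge0.9M$ with probability $1-o(1)$.

So with probability at least $4/5$, mass at least $M/2\ge1$ remains just before the final discard. At that time every station has mass below $\tau$, and the stations of $N$ have none. Hence $|[n]\setminus N|\ge\sqrt n>k$. ∎

### 4.6 Few stations are declared active

**Lemma 10.** At the end, $\mathbb E|Y|=O_\varepsilon(tdL^2/\ell)$.

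*Proof.* By (5), step 2 of the rounds adds at most $2t/\Delta\le2tdL^2/\ell$ stations. The purchases covered by Lemma 8 add $O(t/\ell)$ in expectation. It remains to count the stations added by applications of Lemma 6 and by purchases with $u_C\le1/2$.

Let $\Phi=\sum_{C\in\mathcal C}\varphi_C$. It is nonnegative and initially zero. Each of these remaining operations lowers $\Phi$ by at least $\ell/(16d)$ per station added. It therefore suffices to bound the total increase of $\Phi$.

A heads increases $\Phi$ by at most 1. Indeed, the new claim has weight 1 if $S=\emptyset$, and otherwise has the weight of one of the removed claims.

The only other increases occur when the mass $\kappa$ of a chunk is deleted. Write $|\kappa|$ for its total mass. Since $2L\kappa[C]\le1$, the increase is
$$
\sum_C\varphi_C\big(e^{2L\kappa[C]}-1\big)
\le4L\sum_{(x,A)}\kappa(x,A)\sum_{C\in A}\varphi_C.
$$
Stations that are not overloaded contribute at most $4L\ell|\kappa|$. At this moment at most $n_0$ stations are overloaded, and every inner sum is at most $\Delta\ell$. By (1) and Lemma 7, the overloaded stations contribute at most
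$$4L\cdot n_0\cdot n^{-1/2+o(1)}\cdot\Delta\ell=n^{-\varepsilon+o(1)}\le1.$$

The expected total mass discarded is $M$. There are $O(t)$ calls to Discard, and hence $O(t+LM)$ chunks in expectation. The expected total increase of $\Phi$ is therefore
$$O(t+L\ell M)=O_\varepsilon(tL^2).$$
Multiplying by $16d/\ell$ proves the lemma. ∎

*Proof of Theorem 2.* Since $tdL^2/\ell\le ck$, we may choose $c$ so that $\mathbb E|Y|\le k/10$. By Markov's inequality and Lemma 9, some run of the adversary ends with
$$|Y|<k<|[n]\setminus N|.$$
There are then at least two $k$-element sets $X$ with $Y\subseteq X\subseteq[n]\setminus N$. By Lemma 7, both are consistent with all $t$ answers. So the algorithm has not determined $X$. In particular, it has not found all $k$ active stations. ∎

## 5. What remains open

Our bounds differ by a factor $O((\log\log n)^2)$ in the range of Theorem 2. They do not determine the exponent when $k\ge n^{1/2-o(1)}$, or when $n$ is so large that $\log\log n$ is at least a fixed power of $\log k$. We do not give an explicit construction of the functions in Lemma 4. Nor do we decide whether the tree algorithm can be beaten when successful transmissions are anonymous.
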